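# Core entropy is Hölder continuous in the coefficients of the polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every degree, core entropy is a locally Hölder continuous function of the coefficients wherever it is positive. At every point of the boundary of the Mandelbrot set we find the exact exponent: it is the core entropy divided by the maximal Lyapunov exponent. No assumption is made on recurrence, renormalization, neutral cycles or local connectivity. The main tool is a stability theorem: all but subexponentially many external rays of period $n$ keep their landing points under an exponentially small perturbation.

## 1. Introduction

Let $\mathcal P_d\cong\mathbb C^{d-1}$ be the space of monic centered polynomials of degree $d\ge2$, with the Euclidean norm. Thurston defined the core entropy of a postcritically finite polynomial as the topological entropy on its Hubbard tree [Th]. For arbitrary $f\in\mathcal P_d$, let $B(f)\subset\mathbb T=\mathbb R/\mathbb Z$ be the set of angles whose external ray is smooth and lands together with another smooth ray. Put
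$$h(f)=\log d\cdot\dim_H B(f).$$
This extends Thurston's definition (see [GT, Ga]). On the Mandelbrot set $\mathcal M$ it agrees with the definition of Dudko and Schleicher [DS].

### Known results

Continuity in the external angle was proved by Tiozzo [Ti] and by Dudko and Schleicher [DS], who also proved continuity on $\mathcal M$. Gao and Tiozzo [GT] treated critical portraits of any degree. Recently Gao [Ga] proved that $h$ is continuous on all of $\mathcal P_d$.

Quantitative results are known in combinatorial coordinates. Tiozzo [Ti] proved Hölder continuity in the angle where $h>0$. Haßler and Schleicher [HS] obtained the conjectured exponent $h/\log2$, up to $\varepsilon$, for a class of non-recurrent angles. Kewarth [Ke] proved that the angular exponent is $h/\log d$ for all unicritical portraits with $h>0$, and that it can be smaller for cubic portraits.

In terms of the actual parameter, Guckenheimer [Gu] proved Hölder continuity for the real quadratic family. Dobbs and Mihalache [DM] computed the exponent at almost every real parameter. To my knowledge, no modulus of continuity in the complex coefficients was known, even on $\mathcal M$.

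### New results

Let $K(f)$ be the filled Julia set. The maximal Lyapunov exponent is
$$\chi(f)=\lim_{n\to\infty}\frac1n\log\max_{K(f)}|(f^n)'|.$$
Let $\gamma(f)$ be the supremum of the $\gamma\ge0$ for which $h$ is $\gamma$-Hölder on some neighborhood of $f$. Put
$$\kappa_d=d-1+(d-2)\lfloor 2+\log_2(d-1)\rfloor,\qquad\text{so that }\kappa_2=1 .$$

**Theorem A.** *For every $d\ge2$ and every $f\in\mathcal P_d$,*
$$\gamma(f)\ \ge\ \frac{h(f)}{\kappa_d\,\chi(f)} .$$
*In particular, $h$ is locally Hölder continuous on $\{h>0\}$.*

**Theorem B.** *In the family $z^2+c$, every $c\in\partial\mathcal M$ satisfies*
$$\gamma(c)=\frac{h(c)}{\chi(c)} .$$
*The same formula holds for the restrictions of $h$ to $\mathcal M$ and to $\partial\mathcal M$.*

On $\mathcal M$ we have $\log2\le\chi\le\log4$, so this exponent lies between $h/\log4$ and $h/\log2$. Hölder continuity fails on every neighborhood of a boundary point of zero entropy. I do not know the best value of $\kappa_d$ for $d\ge3$.

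Both theorems rest on the following one. Let $\mathrm{Fix}_n=\{a\in\mathbb T:d^na=a\}$, a set of $d^n-1$ angles.

**Theorem C.** *Let $f_*\in\mathcal P_d$ and $L>e^{\chi(f_*)}$. There are an open ball $U$ about $f_*$ and a constant $C$ with the following property. Suppose $f,g\in U$ and $\|f-g\|\le L^{-n}$. Then for all but at most $\exp(Cn^{3/4})$ angles $a\in\mathrm{Fix}_n$, the ray of angle $a$ is smooth for every polynomial on the segment $[f,g]$, and lands at a repelling point that moves continuously along the segment.*

### Method

Let $q_n(f)$ be the number of ordered pairs of distinct angles in $\mathrm{Fix}_n$ whose rays are smooth and land together. Set
$$h_{\rm per}(f)=\limsup_{n\to\infty}\frac1n\log^+q_n(f).$$
By Theorem C (§3), nearby polynomials have nearly the same $q_n$. A maximum principle in parameter space moves every stable landing pattern to the shift locus (§4). There $q_n$ counts closed paths in a graph whose determinant is holomorphic in the unit disc (§5). The leading zero of this determinant has multiplicity at most $\kappa_d$ (§6). This gives Theorem A for $h_{\rm per}$ (§7).

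In §8 we show that $h_{\rm per}=h$ for every polynomial. That is the only place where Gao's continuity theorem is used. Theorem B is proved in §9.

The graph is a version of Thurston's entropy algorithm, and the determinant method is due to Tiozzo [Ti, GT]. Section 6 extends Kewarth's theorem that the leading zero is simple in the unicritical case [Ke]. The area estimate in §3 is in the spirit of geometric coding trees [P1], and Lemma 3.2 is a variant of a lemma of Przytycki [P2].

## 2. Standard facts

Let $G_f$ be the Green function and $\phi_f$ the Böttcher coordinate of $f$. A ray is *smooth* if it meets no precritical point, that is, no critical point of an iterate. We use the following facts.

**(F1)** $G_f(z)$ is continuous in $(f,z)$, and $f\mapsto\max_{f'(c)=0}G_f(c)$ is proper on $\mathcal P_d$. Where $G_f(z)$ exceeds this maximum, $\phi_f(z)$ is defined and holomorphic in $(f,z)$ [BH].

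**(F2)** A smooth ray with angle in $\mathrm{Fix}_n$ lands at a fixed point of $f^n$ that is repelling or has multiplier $1$. In the repelling case, under small perturbations the ray stays smooth, moves continuously, and lands at the continuation of that point [DH, GM].

**(F3)** $\chi(f)\ge\log d$, because the equilibrium measure has Lyapunov exponent at least $\log d$ [P1]. Moreover, $\chi(f)$ is the supremum of $\frac1p\log|(f^p)'(z)|$ over repelling periodic points $z$, where $p$ is the period of $z$. This is due to Przytycki; see [BE, Theorem P].

## 3. Proof of Theorem C

### 3.1 Setting

Fix $G_0$ so large that, for $f$ near $f_*$, every critical point has $G_f<d^{-4}G_0$. The *depth* of $z$ is $\log_d(G_0/G_f(z))$, so $f$ lowers depth by one. Write $z_f(a,s)$ for the point of depth $s$ on the ray of angle $a$. The ray is *smooth to depth $s$* if it meets no precritical point of depth at most $s$.

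For $|s|\le3$, the coordinates $(a,s)$ are uniformly bi-Lipschitz and depend on $f$ in a Lipschitz way. Fix a disc $\Delta$ about $0$ with $f^{-1}(\Delta)\subset\Delta$ that contains the $1$-neighborhood of all points of depth at least $-3$. Constants $C$ depend only on these choices and on $L$.

Choose $p$ with $|(f_*^p)'|<L^p$ on $K(f_*)$. If $\eta>0$ and $U$ are small, then $|(f^p)'|<L^p$ on $\{G_f\le\eta\}$ for all $f\in U$. An orbit segment ending in $2\Delta$ has boundedly many points outside this set. Hence
$$|(f^k)'(z)|\le CL^k\quad\text{whenever } f\in U \text{ and } f^k(z)\in2\Delta. \tag{3.1}$$

We may assume that $n$ is large. Put
$$\ell=\lceil n^{1/3}\rceil,\qquad m=\lceil n^{2/3}\rceil,\qquad T=n+m,\qquad r=L^{-3\ell}.$$
We have $r^2L^{-T}=L^{-n-o(n)}$, and $L$ may be replaced by a slightly smaller number. So it suffices to treat the case $\|f-g\|\le r^2L^{-T}$. Write $f_t=f+t(g-f)$ and $z_t=z_{f_t}$ for $0\le t\le1$.

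**Motion estimate.** *Let $1\le k\le T$. Let $\zeta(t)$ be either constant or a continuous choice of critical point of $f_t$. If the path $t\mapsto f_t^k(\zeta(t))$ meets $\Delta$, then its length is at most $Cr^2L^{k-T}$.*

Indeed, $\zeta$ is smooth except at finitely many $t$, and the term containing $\zeta'(t)$ in the chain rule vanishes. By (3.1), the speed of the path is at most $CL^k\|f-g\|$ while it is in $2\Delta$. It therefore cannot leave $2\Delta$.

We now discard several sets of angles from $\mathrm{Fix}_n$. Whenever we discard an angle, we discard its whole orbit.

### 3.2 Cells and words

For $j\in\mathbb Z/8$ let
$$Q_j=\{z_f(b,s):\tfrac{j-1}8<b<\tfrac{j+2}8,\ -2<s<1\},$$
$$Q'_j=\{z_f(b,s):\tfrac{j-2}8<b<\tfrac{j+3}8,\ -3<s<2\}.$$
A *cell of level $k$* is a component of some $f^{-k}(Q_j)$. We claim that, summing over cells of all levels,
$$\sum_W(\operatorname{diam}W)^2\le C. \tag{3.2}$$

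Let $W'\supset W$ be the corresponding component of $f^{-k}(Q_j')$. It is a topological disc. By depth, each critical point lies in at most five of its forward images, so $f^k:W'\to Q'_j$ has bounded degree. Thus $W$ has bounded hyperbolic diameter in $W'$, and Koebe's theorem gives $(\operatorname{diam}W)^2\le C\operatorname{area}W'$. Each $W'$ is used boundedly often, and the sets $W'$ lie in $\Delta$ with overlap at most $40$. This proves (3.2).

Let $V$ be the set of critical values of $f^T$, so $|V|\le dT$. Cut $\mathbb T$ at the points $j/8$ and at the angles of the points of $V$ of depth at most $0$. This leaves at most $Cn$ open arcs $I$. Pick $b_I\in I$ in each.

**First discard:** all cut points in $\mathrm{Fix}_n$.

Write $a_1a_2\ldots$ for the base-$d$ digits of $a$. Write $wb$ for the angle whose digits are the word $w$ followed by the digits of $b$. If $b\in I$ and $|w|=k\le T$, then the ray $wb$ is smooth to depth $k$. The points
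$$y(w,I)=z_f(wb_I,k),\qquad |w|=k,$$
are the $d^k$ distinct preimages of $z_f(b_I,0)$ under $f^k$.

For a remaining angle $a$ and $k\le T$, take $j$ with $d^ka\in(j/8,(j+1)/8)$. Let $W_k(a)$ be the component of $f^{-k}(Q_j)$ containing $z_f(a,[k-1,k])$. Consecutive cells $W_k(a)$ intersect.

If $d^ka\in I$, then sliding along $I$ shows that $y(a_1\ldots a_k,I)\in W_k(a)$. Since $f^k$ has bounded degree on a cell,
$$\text{the cell }W_k(a)\text{ determines }a_1\ldots a_k\text{ up to }Cn\text{ choices.} \tag{3.3}$$

### 3.3 The rays down to depth $T$

**Second discard:** all $a$ such that, for some $k\le T$ and some critical point $c$ of $f$, we have $c\in W_k(a)$ and the angle of $f^k(c)$ is within $d^{k-T}$ of $d^ka$.

Given $c$ and $k$, there are at most eight such cells, and so at most $Cn$ words $a_1\ldots a_k$. Each word confines $a$ to two intervals of length at most $2d^{-T}<d^{-n}$. Including orbits, at most $Cn^3$ angles are discarded.

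**Lemma 3.1.** *For every remaining $a$, every $t$ and every $0\le k\le T$, the ray $a$ of $f_t$ is smooth to depth $k$, and $z_t(a,[k-1,k])\subset W_k(a)$.*

*Proof.* We use induction on $k$. The case $k=0$ is clear. Consider the pairs $(t,s)\in[0,1]\times[k-1,k]$ for which the ray $a$ of $f_t$ is smooth to depth $s$. They form a connected set containing $[0,1]\times\{k-1\}$, on which $z_t(a,s)$ is continuous. By the motion estimate, $f^k(z_t(a,s))$ is within $Cr^2$ of $z_f(d^ka,s-k)$, so it lies well inside $Q_j$. By connectedness, $z_t(a,s)\in W_k(a)$.

Suppose that for some $t_1$ the ray ends at a precritical point of depth $s\in(k-1,k]$. By the inductive hypothesis for $da$, this is a critical point $c(t_1)$. By the previous paragraph, $c(t_1)\in W_k(a)$.

Continue $c(t)$ back to $t=0$. By the motion estimate, $f^k(c(t))$ stays in $Q_j$, so $c(0)\in W_k(a)$. The same estimate puts the angle of $f^k(c(0))$ within $Cr^2L^{k-T}$ of $d^ka$. This is at most $d^{k-T}$ because $L\ge d$. So $a$ was discarded, a contradiction. ∎

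### 3.4 Most orbits contain a good angle

**Lemma 3.2.** *If $y$ escapes and $f^\ell(y)\in\Delta$, then $f^\ell$ is at most $d^{d-1}$-to-one on the disc $D(y,30r)$.*

*Proof.* By (3.1), for $j\le\ell$ the map $f^j$ sends this disc into $D_j=D(f^jy,\rho)$, where $\rho=CL^{-2\ell}$. There is a constant $C_1$ such that $f$ is injective on $D_j$ unless a critical point lies within $C_1\rho$ of $f^jy$. Indeed, otherwise $\arg f'$ varies by less than $\pi$ on the convex set $D_j$.

Suppose the same critical point occurs in this way at two times $j<j'$. Let $D'=D(f^jy,4C_1\rho)$. Then $|f'|\le C\rho$ on $D'$. So $f^{j'-j}(D')$ has diameter at most $C\rho^2L^\ell<C_1\rho$, and it contains $f^{j'}y$. Hence $f^{j'-j}(D')\subset D'$, which is impossible because $y$ escapes.

Thus $f$ fails to be injective on at most $d-1$ of the discs $D_j$. ∎

Call a remaining angle $a$ *good* if

* (a) $\operatorname{diam}W_k(a)\le r/(n+1)$ for $m\le k\le T$, and
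* (b) $\operatorname{dist}(W_m(a),V)\ge10r$.

Condition (a) implies that $W_m(a)\cup\dots\cup W_T(a)$ has diameter at most $r$.

**Lemma 3.3.** *At most $\exp(Cn^{2/3}\log n)$ remaining angles have no good angle in their orbit.*

*Proof.* Let $a$ be such an angle, and let $I\ni d^Ta$. Put
$$y_i=y(a_{i+1}\ldots a_T,I)\in W_{T-i}(d^ia).$$
Then $f(y_i)=y_{i+1}$. Given $I$, the point $y_i$ determines $a_{i+1}\ldots a_T$.

We cut the digits into blocks. Start at $i=0$. While $i<n$, form a block beginning with $a_{i+1}$, and advance $i$ by its length. The block is *long*, with $m$ digits, if (a) fails for $d^ia$. Otherwise it is *short*, with $\ell$ digits. The last block ends at a position in $[n,T]$.

There are at most $Cn$ choices of $I$, at most $2^{n/\ell+2}$ sequences of block types, and at most $d^m$ choices of the digits after the last block up to position $T$. We now reconstruct the blocks from right to left.

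A long block is the beginning of a word attached to a cell of diameter greater than $r/(n+1)$. By (3.2) and (3.3), it has at most $Cn^3r^{-2}$ possible values.

For a short block, (a) holds and (b) fails for $d^ia$. So $y_i$ is within $11r$ of $V$. The point $f^\ell(y_i)=y_{i+\ell}$ is already known. By Lemma 3.2 there are at most $Cn$ possibilities for $y_i$, and hence for the block.

The number of angles is therefore at most
$$Cn\cdot2^{n/\ell+2}\,d^m\,(Cn^3r^{-2})^{n/m+1}(Cn)^{n/\ell+1}\le\exp(Cn^{2/3}\log n).\qquad∎$$

**Third discard:** the angles of Lemma 3.3.

### 3.5 Trapping the tail of the ray

Let $a$ be good, let $I\ni d^Ta$, and put $y=y(a_{n+1}\ldots a_T,I)$. Since $d^na=a$, we have $y\in W_m(a)$. By (b), all branches of $f^{-n}$ are defined on $D(y,10r)$. Let $\Phi$ be the branch with $\Phi(y)=y(a_1\ldots a_T,I)$. It maps $W_m(a)$ onto $W_T(a)$, and so it maps $z_f(a,m)$ to $z_f(a,T)$.

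**Fourth discard:** all good $a$ with $\operatorname{diam}\Phi(D(y,4r))>r$.

There are at most $Cnd^m$ choices of $(I,y)$. For each, the branches have disjoint images in $\Delta$. By Koebe's theorem, at most $Cr^{-2}$ of them give diameter greater than $r$. The triple $(I,y,\Phi)$ determines $a$. So the four discards together remove at most $\exp(Cn^{3/4})$ angles.

Every remaining orbit contains a good angle $a$. For this angle,
$$\Phi(D(y,4r))\subset\overline D(y,2r).$$
Let $D=D(y,3r)$. By (b) and the motion estimate, $D$ contains no critical value of any $f_t^n$. So $\Phi|_D$ extends to a continuous family $\Phi_t$ of branches of $f_t^{-n}$.

The motion estimate also gives $|f^n(\Phi_t(z))-z|<r$ on $D$. By connectedness,
$$\Phi_t(D)\subset\Phi(D(y,4r))\Subset D.$$
Thus $\Phi_t$ has an attracting fixed point $x_t$, continuous in $t$, which attracts all of $D$.

By Lemma 3.1 and (a), the arc $\sigma_t=z_t(a,[m,T])$ lies in $D$. By continuity in $t$, we have $\Phi_t(z_t(a,m))=z_t(a,T)$. So the arcs $\Phi_t^j(\sigma_t)$, $j\ge0$, continue the ray. They contain no precritical point, because they are univalent pullbacks of $\sigma_t$. They converge to $x_t$, which is repelling for $f_t$. The other rays of the orbit are images of this one. Theorem C is proved. ∎

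## 4. Moving a landing pattern to the shift locus

Let $\mathcal Q\cong\mathbb C^{d-1}$ be the space of monic centered polynomials with marked critical points $c_1,\dots,c_{d-1}$. It is a finite branched cover of $\mathcal P_d$. If $c_i$ escapes, put $\omega_i(f)=\phi_f(f^M(c_i))$ for a large integer $M$.

Call $f$ *irrational* if $\arg\omega_i(f)/2\pi$ is irrational for every escaping $c_i$. Then all periodic rays of $f$ are smooth.

Irrational polynomials are dense by Baire's theorem, because $\omega_i$ is nowhere locally constant. Indeed, otherwise the pluriharmonic function $G_f(c_i)$ would be constant on a component of $\{G_f(c_i)>0\}$. That component would then be open and closed in $\mathcal Q$, which is impossible.

Call $f$ a *generic shift polynomial* if all $c_i$ escape and the numbers $\arg\omega_i(f)/2\pi$, together with $1$, are rationally independent.

For $f\in\mathcal Q$ define
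$$X_f=\{g:\ G_g(c_i)=G_f(c_i)\text{ for all }i,\ \ \omega_i(g)=\omega_i(f)\text{ for all escaping }c_i\}.$$

**Lemma 4.1.** *Suppose exactly $k$ critical points of $f$ escape. Let $\Omega\subset\mathcal Q$ be an open set on which at most $k$ escape. Then $X_f$ is compact, and $X_f\cap\Omega$ is locally defined by $k$ holomorphic equations. In particular, if $k<d-1$, each point of $X_f\cap\Omega$ lies on a non-constant holomorphic disc in $X_f\cap\Omega$.*

*Proof.* Compactness follows from (F1). Near a point of $X_f\cap\Omega$ the same $k$ critical points escape, so the others do not. There the equations $\omega_i(g)=\omega_i(f)$ imply the remaining conditions. ∎

Let $\delta_N(f)$ be the product of the discriminants of $f^n(z)-z$ for $n\le N$. It is a nonzero polynomial on $\mathcal Q$. Let $\mathcal O_N$ be the set where $\delta_N\ne0$ and all rays of period at most $N$ are smooth.

By (F2), $\mathcal O_N$ is open, and the pattern in which these rays land together is constant on each component. It is dense, since it contains every irrational $f$ with $\delta_N(f)\ne0$.

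**Proposition 4.2.** *Every component $\Omega$ of $\mathcal O_N$ contains a generic shift polynomial.*

*Proof.* Let $k$ be the maximal number of escaping critical points in $\Omega$. Since escape is an open condition, some irrational $f\in\Omega$ attains it. Suppose $k<d-1$.

Every $g\in X_f$ is irrational. So a limit point of $X_f\cap\Omega$ at which $\delta_N\ne0$ lies in $\mathcal O_N$, and hence in $\Omega$. Therefore $|\delta_N|$ attains its supremum over $X_f\cap\Omega$ on a nonempty compact set $Z\subset X_f\cap\Omega$.

Take a point of $Z$ of maximal Euclidean norm, and a disc through it as in Lemma 4.1. By the maximum principle, $\delta_N$ is constant on the disc, so the disc lies in $Z$. The norm then has an interior maximum on a non-constant holomorphic disc. This is a contradiction.

So $k=d-1$. Now $X_f$ is a compact analytic subset of $\mathcal Q$, and hence finite. The map $(\omega_1,\dots,\omega_{d-1})$ is therefore open near $f$, and the result follows. ∎

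## 5. Ray pairs as closed paths

### 5.1 Diagrams

A *diagram* $\nu$ consists of a tree with vertex set $\{1,\dots,d\}$ and edge set $E$, together with a labelling
$$\nu:P=E\times\mathbb Z_{\ge0}\to\{1,\dots,d\}.$$
For $x=(e,j)$, call $j$ the *height* of $x$ and put $x^+=(e,j+1)$. We identify $e$ with $(e,0)$.

Define $\tau_i:P\to P$ as follows. If $\nu(x)=i$, then $\tau_i(x)=x^+$. Otherwise $\tau_i(x)$ is the first edge on the tree path from $i$ to $\nu(x)$. For a word $w=w_1\ldots w_n$ put $\tau_w=\tau_{w_n}\circ\dots\circ\tau_{w_1}$.

The graph $\Gamma$ has as vertices the ordered pairs of distinct points of $P$. It has an arrow $(x,y)\to(\tau_ix,\tau_iy)$, labelled $i$, whenever $\tau_ix\ne\tau_iy$. This happens exactly when $i$ lies on the tree path from $\nu(x)$ to $\nu(y)$.

If $\nu(x)=\nu(y)$, the only child of $(x,y)$ is $(x^+,y^+)$. Otherwise the pair is called *separated*. If the tree path has edges $e_1,\dots,e_k$, the children are then
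$$(x^+,e_1),\ (e_1,e_2),\ \dots,\ (e_k,y^+). \tag{5.1}$$

Let $q_n(\nu)$ be the number of closed paths of length $n$ with a marked starting vertex. Such paths involve only heights less than $n$. So $q_n$ is a locally constant function on the compact space of diagrams, with the product topology.

**Proposition 5.1.** *For a generic shift polynomial $g$ there is a diagram $\nu$ with $q_n(g)=q_n(\nu)$ for all $n$. At most $(d-1)n$ rays with angles in $\mathrm{Fix}_n$ land at any one point.*

*Proof.* By rational independence, the critical points are simple, and the gradient line of $G_g$ from each critical value to infinity meets no precritical point. Call these lines *legs*. Their angles $\theta_e$ are irrational, and the angles $d^j\theta_e$ are all distinct.

Two preimages of each leg meet at the corresponding critical point. These $d-1$ disjoint curves cut the plane into $d$ regions. Their dual tree is the tree of our diagram. Let $A_i\subset\mathbb T$ be the closed set of angles belonging to region $i$. It has length $1/d$. Identify $(e,j)$ with $d^j\theta_e$, and label it by the set $A_i$ containing it.

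Let $\Sigma$ be the complement of the legs and all their forward images. It is simply connected and contains the Julia set. The $d$ branches of $g^{-1}$ map $\Sigma$ into itself, one into each region. They contract the hyperbolic distance of $\Sigma$ uniformly on the Julia set. Hence two smooth rays land together if and only if their angles have the same itinerary with respect to the $A_i$.

The map $\tau_i$ extends to a continuous monotone circle map of degree one. It equals $a\mapsto da$ on $A_i$ and is constant on each complementary arc. For a word $w$ of length $n$, the fixed points of $\tau_w$ are of two kinds:

1. the angles in $\mathrm{Fix}_n$ with itinerary $w$, where the slope is $d^n$;
2. points of $P$ of height less than $n$, where $\tau_w$ is locally constant.

At the two kinds, the graph of $\tau_w$ crosses the diagonal in opposite directions. So there are equally many of each, say $k_w\le(d-1)n$; compare [GM]. Both $q_n(g)$ and $q_n(\nu)$ equal $\sum_wk_w(k_w-1)$. ∎

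By (F2), the density of $\mathcal O_n$, and Proposition 4.2, we obtain for every $f\in\mathcal P_d$:
$$\text{at most }(d-1)n\text{ rays with angles in }\mathrm{Fix}_n\text{ land at any repelling point.} \tag{5.2}$$

### 5.2 The determinant

For an induced subgraph $\Gamma'\subset\Gamma$ with $q_n'$ closed paths of length $n$, put
$$\lambda(\Gamma')=\max\bigl(1,\limsup (q'_n)^{1/n}\bigr),\qquad D_{\Gamma'}(t)=\exp\Bigl(-\sum_{n\ge1}\frac{q_n'}nt^n\Bigr).$$

**Lemma 5.2.**

(i) *The $n$-th Taylor coefficient of $D_{\Gamma'}$ has modulus at most $e^{C\sqrt n}$, where $C$ depends only on $d$. The function $D_{\Gamma'}$ has no zero in $|t|<1/\lambda(\Gamma')$. It vanishes at $1/\lambda(\Gamma')$ if $\lambda(\Gamma')>1$.*

(ii) *The number of paths of length $n$ in $\Gamma'$ from a given vertex has exponential growth rate at most $\lambda(\Gamma')$.*

*Proof.* For a pair, let $H$ be the larger height and $\delta\ge0$ the difference of the heights. Exactly one outgoing arrow replaces the higher point $x$ by $x^+$; in case of a tie, use the first point. This arrow increases $H$ by one. Call the other arrows *drops* of size $\delta$. A drop increases $H$ by at most $1-\delta$.

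Call a pair *basic* if it contains a point of height $0$. All children of a separated pair are basic. So a separated pair that can be reached from a basic pair is the first separated pair in a sequence $(x,y),(x^+,y^+),\dots$ with $(x,y)$ basic. Hence at most $J=2(d-1)^3$ drops of each size can be reached from basic pairs.

The number of sets of such drops with total size at most $n$ is at most
$$e^{ns}\prod_{\delta\ge0}(1+e^{-s\delta})^J\le e^{C\sqrt n},\qquad s=n^{-1/2}.$$

The $n$-th coefficient of $D_{\Gamma'}$ is a signed count of unions of disjoint simple cycles of total length $n$. This is the usual expansion of a determinant, applied to a large finite subgraph. Every cycle contains a drop. Such a union is determined by its set of drops, and their total size is at most $n$ because $H$ returns to its initial value on each cycle. This gives the coefficient bound. The statement on zeros follows from Pringsheim's theorem applied to $-tD'_{\Gamma'}/D_{\Gamma'}=\sum q_n't^n$.

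For (ii) we may start at a basic pair, since a path does not branch before it meets a separated pair. The same count shows that there are $e^{O(\sqrt n)}$ self-avoiding paths $\pi$ of length $n$ from this pair.

Let $0<t<1/\lambda(\Gamma')$. A path with loop erasure $\pi$ is obtained by inserting, at each vertex of $\pi$, a closed path avoiding the earlier vertices. By Cramer's rule, the sum of $t^{\rm length}$ over these paths telescopes to
$$t^{|\pi|}\,\frac{D_{\Gamma'\setminus\pi}(t)}{D_{\Gamma'}(t)}\le\frac{t^{|\pi|}}{D_{\Gamma'}(t)}.$$
The sum over $\pi$ converges, which proves (ii). ∎

## 6. The multiplicity of the leading zero

**Proposition 6.1.** *If $\lambda=\lambda(\Gamma)>1$, the zero of $D_\Gamma$ at $1/\lambda$ has multiplicity at most $\kappa_d$.*

*Proof.* Call a strongly connected component $\mathcal C$ of $\Gamma$ *maximal* if $\lambda(\mathcal C)=\lambda$.

**Step 1: the multiplicity is the number of maximal components.** Let $S$ be the finite set of pairs with $H\le N$. Cycles avoiding $S$ have length greater than $N$. By Lemma 5.2(i), $D_{\Gamma\setminus S}\to1$ locally uniformly as $N\to\infty$. Fix $N$ with $\lambda(\Gamma\setminus S)<\lambda$.

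Let $R(t)$ be the matrix of generating functions of first-return paths to $S$. By Lemma 5.2(ii), it is holomorphic in a disc of radius greater than $1/\lambda$. The Schur complement formula gives
$$D_\Gamma=D_{\Gamma\setminus S}\det(1-R).$$
The same formula holds for each component and its irreducible block of $R$.

The Perron root of each block is less than $1$ for $0<t<1/\lambda$. It equals $1$ at $t=1/\lambda$ exactly for the maximal components. It is a simple eigenvalue with positive derivative in $t$. So each maximal component contributes a simple zero.

**Step 2: equivalence relations.** For a maximal $\mathcal C$, write $x\sim_{\mathcal C}y$ if $x=y$ or if no path leads from $(x,y)$ to $\mathcal C$. This relation is preserved by every $\tau_i$. We show that it is an equivalence relation.

Three distinct points remain distinct under $\tau_i$ only if $i$ is the median of their labels. So at most one word of each length keeps them distinct.

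Fix $v\in\mathcal C$. Let $F_n(x,y)$ count the words $w$ of length $n$ with $(\tau_wx,\tau_wy)=v$, and put $E_n(x,y)=F_n(x,y)-F_n(y,x)$. By the previous remark,
$$F_n(x,z)\le F_n(x,y)+F_n(y,z)+1,\qquad |E_n(x,y)+E_n(y,z)-E_n(x,z)|\le3 .$$
By (5.1), $|E_{n+1}(x,y)-E_n(x^+,y^+)|\le3d$. Hence $|E_n|\le3dn+1$.

Since $\mathcal C$ is not a single cycle, $F_n(x,y)$ grows exponentially along a subsequence whenever $(x,y)$ reaches $\mathcal C$. Otherwise it vanishes. Symmetry and transitivity follow.

**Step 3: nested cycles of classes.** Number the maximal components so that $\mathcal C_k$ does not reach $\mathcal C_j$ for $j<k$. Let $\sim_k$ be the intersection of the relations $\sim_{\mathcal C_j}$ for $j<k$; the relation $\sim_1$ has a single class. Every pair in $\mathcal C_k$ is $\sim_k$-equivalent.

By (5.1), the successor map induces a map $X\mapsto X^+$ on $\sim_k$-classes, and all children of a pair in $X$ lie in $X^+$. So $\mathcal C_k$ lies over one cycle of classes. Let $p_k$ be the length of this cycle, $Z_k\subset P$ the union of its classes, and $S_k=Z_k\cap E$.

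A pair in $X$ has at most $1+|X^+\cap E|$ children. Therefore
$$\lambda^{p_k}\le2^{|S_k|}. \tag{6.1}$$
In particular $S_k\neq\emptyset$.

For $j<k$, the relation $\sim_k$ refines $\sim_j$. So either $Z_j\cap Z_k=\emptyset$, or $Z_k\subset Z_j$ and $p_j$ divides $p_k$. Thus any two of the sets $S_k$ are nested or disjoint. Since $|E|=d-1$, at most $d-1$ distinct singletons and at most $d-2$ distinct larger sets occur.

**Step 4: repetitions.** Suppose $j<k$ and $S_j=S_k$. We claim that
$$p_k\ge2p_j,\qquad\lambda^{p_k}\ge2,\qquad|S_k|\ge2. \tag{6.2}$$
Write $p=p_k$, and write $\approx$ for $\sim_{\mathcal C_j}$. Call $(x,y)$ *live* if $x,y\in Z_k$, $x\sim_jy$ and $x\not\approx y$.

On a closed path each coordinate has height $0$ at some time. So every point occurring in $\mathcal C_j$ is an iterated successor of a point of $S_j=S_k$, and lies in $Z_k$. Hence the pairs of $\mathcal C_j$ are live. Two distinct $\sim_k$-classes in $Z_k$ therefore lie in one $\sim_j$-class, and $p_k\ge2p_j$.

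Since $S_j=S_k$, a child of a live pair is live exactly when its points are not $\approx$-equivalent. Every live pair has a live child. Say that it *splits* if it has at least two. This depends only on the $\approx$-classes of its two points.

If $(x,y)$ does not split, then by (5.1) its live child has the classes of $(x^+,y^+)$. So if $p$ consecutive generations did not split, the classes would repeat, and no later generation would split. This is impossible, because the pair reaches a vertex of $\mathcal C_j$ with two children in $\mathcal C_j$. The number of live paths thus doubles at least every $p$ steps. Lemma 5.2(ii) gives $\lambda^p\ge2$.

Finally, suppose $S_k=\{e\}$. A splitting pair then has exactly the two children $(x^+,e)$ and $(e,y^+)$, so $x^+\not\approx e$ and $y^+\not\approx e$. Start from a live pair containing $e$, as generation $0$. If generations $0,\dots,p-2$ do not split, then generation $p-1$ has a point $x$ with $x^+\approx e$. It does not split either, which we have excluded. So the number of live paths doubles at least every $p-1$ steps. This gives $\lambda^{p-1}\ge2$, contrary to (6.1). The claim (6.2) is proved.

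So each singleton occurs at most once among the $S_k$. If a set of size $s$ occurs $\mu\ge2$ times, then (6.1) and (6.2) give $2^{\mu-2}\le s\le d-1$. There are therefore at most $\kappa_d$ maximal components. ∎

## 7. Hölder continuity of $h_{\rm per}$

**Proposition 7.1.** *The function $h_{\rm per}$ is continuous on $\mathcal P_d$ and satisfies the conclusion of Theorem A.*

*Proof.* Take $f_*$, $L$ and $U$ as in Theorem C. Let $f,g\in U$ with $\|f-g\|\le L^{-n}$.

Repelling points are simple roots of $f_t^n(z)-z$. So two non-exceptional rays land together for $f$ if and only if they do for $g$. If there are $X$ exceptional angles, then by (5.2) at most $2X(X+dn)$ co-landing pairs involve one of them. Thus
$$|q_n(f)-q_n(g)|\le\exp(Cn^{3/4}). \tag{7.1}$$

Given $f\in U$ and $N$, choose a polynomial in $U$ within $L^{-N}$ of $f$ that lifts to $\mathcal O_N$. By Propositions 4.2 and 5.1, its numbers $q_1,\dots,q_N$ are those of a diagram. Let $\nu_f$ be a limit point of these diagrams as $N\to\infty$. Then
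$$|q_n(f)-q_n(\nu_f)|\le\exp(Cn^{3/4})\quad\text{for all }n. \tag{7.2}$$
Let $D_f$ be the determinant of $\nu_f$, and put $t_f=e^{-h_{\rm per}(f)}$. By (7.2) and Lemma 5.2, $D_f$ has no zero in $|t|<t_f$, and $D_f(t_f)=0$ if $t_f<1$.

Now let $\|f-g\|\le L^{-N}$, and put
$$u(t)=\exp\sum_{n\le N}\frac{q_n(\nu_f)-q_n(\nu_g)}n\,t^n.$$
Fix $\rho<1$. By (7.1), (7.2) and Lemma 5.2, the functions $u^{\pm1}$, $D_f$ and $D_g$ are bounded on $|t|\le\rho$, independently of $f$, $g$ and $N$. Also $D_g-uD_f=O(t^{N+1})$ at $0$. Schwarz's lemma gives
$$|D_g(t)-u(t)D_f(t)|\le C_\rho(|t|/\rho)^N\qquad(|t|\le\rho). \tag{7.3}$$

Take $f=f_*$ and let $g\to f_*$, with $N\to\infty$. Then $D_g/u\to D_{f_*}$ locally uniformly in the unit disc. By Hurwitz's theorem, $t_g\to t_{f_*}$. This proves continuity.

Suppose now that $t_{f_*}<\rho<1$. Let $\kappa\le\kappa_d$ be the multiplicity of this zero. Take a small closed disc about $t_{f_*}$ containing no other zero of $D_{f_*}$. For $g$ near $f_*$, the function $D_g$ has exactly $\kappa$ zeros $\zeta_i$ in this disc, and is bounded away from zero on its boundary. By the minimum principle,
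$$|D_g(t)|\ge C^{-1}\prod_{i=1}^\kappa|t-\zeta_i|$$
on the disc, with $C$ independent of $g$.

Let $f\ne g$ be near $f_*$, with $t_f\le t_g$. Evaluate (7.3) at $t=t_f$ and use $|\zeta_i|\ge t_g$. We get
$$(t_g-t_f)^\kappa\le C(t_f/\rho)^N,\qquad N=\Bigl\lfloor\frac{-\log\|f-g\|}{\log L}\Bigr\rfloor .$$
We may take $\rho$ close to $1$, $L$ close to $e^{\chi(f_*)}$, and the neighborhood small. This gives every Hölder exponent below $h_{\rm per}(f_*)/(\kappa\chi(f_*))$. ∎

## 8. Periodic rays compute core entropy

The next result completes the proof of Theorem A.

**Theorem 8.1.** *$h=h_{\rm per}$ on $\mathcal P_d$.*

*Proof.* **Step 1: generic shift polynomials.** Let $g$ be one, with the notation of Proposition 5.1. Up to finitely many points, the angles with a given itinerary of length $n$ form at most $dn$ arcs of total length $d^{-n}$. So countably many infinite itineraries may be ignored when computing dimension.

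Let $a\neq b$ have the same itinerary, with orbits avoiding $P$. Follow the two arcs between them under the corresponding maps $\tau_i$. Neither arc can be expanded forever. So each eventually contains a flat piece, and from then on it contains a point of $P$. A tail of the itinerary therefore labels a path in $\Gamma$. Lemma 5.2(ii) gives $h(g)\le h_{\rm per}(g)$.

Conversely, if $q_n(g)>0$, some vertex $(x,y)$ carries $M\ge q_n(g)/(dn)^2$ closed paths of length $n$. The corresponding maps $\tau_w$ send each of the two arcs between $x$ and $y$ onto itself. So every infinite concatenation of these words is an itinerary of an angle in each closed arc.

The angles with such itineraries form a compact set invariant under multiplication by $d^n$. Apart from countably many itineraries, this set lies in $B(g)$. An arc of length $d^{-j}$ meets only $O(j)$ itineraries of length $j$. So the set has box dimension at least $\log M/(n\log d)$. For compact invariant sets, box dimension equals Hausdorff dimension [Fu]. Hence $h(g)\ge h_{\rm per}(g)$.

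**Step 2: all polynomials.** Both functions are continuous, by [Ga, Theorem 1.1] and Proposition 7.1. Let $\mathcal E_k\subset\mathcal Q$ be the open set where at least $k$ critical points escape. Generic shift polynomials are dense in $\mathcal E_{d-1}$, by the last paragraph of the proof of Proposition 4.2. So the two functions agree on $\mathcal E_{d-1}$.

Assume they agree on $\mathcal E_{k+1}$, and hence on its closure. Let $f$ be an irrational polynomial in $\Omega=\mathcal E_k\setminus\overline{\mathcal E_{k+1}}$.

Both functions are constant on any holomorphic disc in $X_f$. Indeed, outside a fixed countable set of irrational angles, the rays are smooth over the whole disc and form a holomorphic motion. By the $\lambda$-lemma [MSS], the motion extends to the closure of their union by homeomorphisms. So it preserves landing and co-landing. Thus each $q_n$ is constant, and $B(g)$ changes by at most a countable set.

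Consider the compact set of $g\in X_f$ with $h(g)=h(f)$ and $h_{\rm per}(g)=h_{\rm per}(f)$. Take a point $g$ of maximal norm in it. By Lemma 4.1 and the maximum principle, $g\notin\Omega$. So $g\in\overline{\mathcal E_{k+1}}$, and therefore $h(f)=h_{\rm per}(f)$.

By density the functions agree on $\mathcal E_k$. Descending induction reaches $\mathcal E_0=\mathcal Q$. ∎

## 9. Proof of Theorem B

The lower bound is Theorem A. For the upper bound, write $f_c(z)=z^2+c$. Let $c_0\in\partial\mathcal M$, and let $z(c)$ be the continuation of a repelling point of $f_{c_0}$. Let $p$ be its period and $\mu(c)$ its multiplier.

We find Misiurewicz parameters $c_*$ arbitrarily close to $c_0$ such that, on no neighborhood of $c_*$ in $\partial\mathcal M$, is $h$ Hölder with exponent greater than
$$\frac{p\,h(c_*)}{\log|\mu(c_*)|}. \tag{9.1}$$
By continuity of $h$ and (F3), this proves the theorem.

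**Step 1: choice of $c_*$.** Let $\alpha,\beta$ be the usual fixed points. By Montel's theorem, we first move $c_0$ slightly so that the critical orbit lands on $\beta$. The rays landing at $\alpha$ then separate the critical value from $\beta$, and those at $-\alpha$ separate $\alpha$ from $\beta$. This configuration is stable.

By Montel's theorem again, we move much less, to a parameter $c_*$ whose critical orbit lands on $z=z(c_*)$ after spending at least $p$ consecutive steps near $\beta$. Write $f=f_{c_*}$. For some $j$, the arc $[c_*,f^{jp}(c_*)]$ in the Julia set passes through $\alpha$ and $-\alpha$, and hence through $0$.

Let $\mathcal H$ be the Hubbard tree, with vertices at $0$, the postcritical points and the branch points. We use two standard properties: $c_*$ is an endpoint of $\mathcal H$, and every nondegenerate arc in $\mathcal H$ has an iterate containing $0$. So every edge eventually covers the edge $e_0$ at $c_*$.

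The edges in $Y=\bigcup_kf^k(e_0)$ thus form an irreducible block of the Markov matrix. The components of $Y$ are permuted cyclically. Their number divides $p$, because $z\in Y$. So $c_*$ and $f^{jp}(c_*)$ lie in the same component, which then contains both $0$ and $f(0)$. Hence $Y$ is connected, and $Y=\mathcal H$.

The Markov matrix $A$ is therefore irreducible. Its spectral radius is $\lambda=e^{h(c_*)}>1$, and periodic points are dense in $\mathcal H$.

**Step 2: nearby parameters.** This construction follows [Ta]. Let $f^l(c_*)=z$. Let $s$ be a multiple of $p$ such that $f^s$ fixes the rays at $z$. On a small disc $D$ about $z$, let $\psi_c$ be the branch of $f_c^{-s}$ fixing $z(c)$. Let $\xi_c$ be the branch of $f_c^{-l}$ with $\xi_{c_*}(z)=c_*$.

Choose a periodic point $y$ close to $z$ on the branch of $\mathcal H$ that $\xi_{c_*}$ maps into $e_0$. Put
$$y_k(c)=\xi_c\psi_c^k(y(c)),\qquad y_k=y_k(c_*).$$
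Then $f^{l+ks}$ maps $[y_k,c_*]\subset e_0$ homeomorphically onto $[y,z]$. Fix an external angle $\theta$ of $c_*$. Since $y_k$ separates $c_*$ from $\beta$, it receives two rays with angles $0<a_k<\theta<b_k<1$.

For $c\in\mathcal M$ in a neighborhood of $c_*$ independent of $k$, these rays land at $y_k(c)$. To see this, use local connectivity of the Julia set of $f$ to choose $\eta>0$ such that every ray of $f$ landing in $\frac12D$ stays in $\frac34D$ at potentials at most $\eta$. For $c$ near $c_*$, the parts of those rays with potential in $[2^{-s}\eta,\eta]$ remain in $D$. By (F2), so do the whole tails of the rays at $y(c)$. Pulling back inductively by $\psi_c$, and finally by $\xi_c$, gives the assertion.

By the transversality theorem of Douady and Hubbard [DH, Ta], the function $f_c^l(c)-z(c)$ has a simple zero at $c_*$. Rouché's theorem then gives Misiurewicz parameters $c_k\in\partial\mathcal M$ with $c_k=y_k(c_k)$ and
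$$|c_k-c_*|\le|\mu(c_*)|^{-ks/p+o(k)}. \tag{9.2}$$

**Step 3: the loss of entropy.** We use Milnor's theorems on orbit portraits [Mi, Theorems 1.1 and 1.2]. A cycle whose points each receive at least two rays has a characteristic arc $I\subset(0,1)$. This arc contains no angle of the cycle, and its sector contains the critical value but not the critical point. A repelling cycle with the same rays exists throughout the parameter wake bounded by the endpoints of $I$.

Take such a cycle of $f_{c_k}$. Its characteristic arc contains $a_k$ and $b_k$, and hence $\theta$. The parameter ray $\theta$ lands at $c_*$ [DH], so $f$ has a cycle with the same rays. This cycle lies in $\mathcal H$, because one of its points separates $0$ from $c_*$. It avoids $(y_k,c_*]$, because it has no angle in $(a_k,b_k)$.

The arc $(y_k,c_*]$ contains a Markov cylinder of length $j=ks+O(1)$, namely the pullback of a fixed cylinder in $(y,z)$. By (5.2) and Theorem 8.1, $h(c_k)$ is at most the entropy of the admissible sequences that avoid this word.

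We estimate that entropy as follows; compare [Li]. In the Parry Markov chain of $A$, every admissible word of length $n$ has probability comparable to $\lambda^{-n}$. By irreducibility, from any state the forbidden word appears within the next $j+C$ steps with probability at least $C^{-1}\lambda^{-j}$. So at most
$$C\lambda^n\bigl(1-C^{-1}\lambda^{-j}\bigr)^{\lfloor n/(j+C)\rfloor}$$
words of length $n$ avoid it. For large $k$ this yields
$$h(c_*)-h(c_k)\ge\frac{e^{-ks\,h(c_*)}}{Ck}.$$
Together with (9.2), this excludes every exponent greater than (9.1). ∎
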